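\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Lem}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\bL}{\mathbf L}
\newcommand{\bG}{\mathbf G}
\newcommand{\bK}{\mathbf K}
\newcommand{\bM}{\mathbf M}

\begin{document}

\title[Zeroes of Rankin--Selberg twists]{Simple critical zeroes and GUE
statistics for Rankin--Selberg twists of large rank}
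\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be any cuspidal automorphic representation of $\GL_m(\A_\Q)$. We
study $L(s,\pi\times\sigma)$ as $\sigma$ runs over a harmonically weighted family
of cusp forms on $\GL_N$ of conductor $\asymp_N q$. We prove that the rescaled
zeroes converge in law to the sine process when $q\to\infty$ through a suitable
infinite set of primes and then $N\to\infty$. The Riemann hypothesis, the
Ramanujan conjecture and self-duality are not assumed. Consequently, given
$\epsilon>0$, there is a rank $N$ for which most of these $L$-functions have a
proportion at least $1-\epsilon$ of their zeroes up to height $\log q$ simple and
on the critical line. The proof uses a log-free zero-density estimate to construct
mollifiers whose length is an arbitrary power of the conductor.
\end{abstract}

\maketitle

\section{Introduction and Results}

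A zero-density estimate shows that few zeroes lie far from the critical line.
Akbary and Trudgian \cite{AT} obtained a log-free estimate of this kind for
Rankin--Selberg $L$-functions, under a hypothesis on the coefficients and, beyond
degree two, a self-duality condition. Soundararajan and Thorner \cite{ST} removed
both restrictions, and Pascadi and Thorner \cite{PT} proved an unconditional
version for families. These estimates are non-trivial only near the line
$\Re(s)=1$. They stand in for the expectation that the zeroes are on the critical
line, are simple, and are spaced like the eigenvalues of a large random unitary
matrix. In this paper we establish all three properties, asymptotically, for the
twists of an arbitrary cuspidal representation by cusp forms of large rank.

The spacing law was conjectured by Montgomery \cite{Mo} for $\zeta(s)$, and by
Katz and Sarnak \cite{KS} for families. The results on it in the literature over
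number fields, such as those of Rudnick and Sarnak \cite{RS}, restrict the Fourier
support of the test functions. Alp\"oge and Furman \cite{AF} showed that more than
two thirds of the zeroes of $\zeta(s)$ are simple and critical. Positive
proportions of critical zeroes are known for families of Dirichlet twists in degree
at most three \cite{CIS,CKLT}. A formal proof of the Riemann hypothesis for
Dirichlet $L$-functions has recently been announced (see \cite{Ba}), but in higher
degree even a zero-free half-plane is open (see \cite{So}). We make no use of that
announcement.

A \emph{cuspidal representation} will mean a unitary cuspidal automorphic
representation of some $\GL_n(\A)$, $\A=\A_\Q$, whose central character is trivial
on the positive reals. We fix one such representation $\pi$, of degree $m$ and
conductor $q_\pi$.

For each $N>m$ fix a unitary supercuspidal representation $\varrho$ of
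$\GL_N(\Q_2)$; its purpose is to exclude Eisenstein series. For a prime
$q\nmid2q_\pi$ let $\mathcal F_N(q)$ be the set of cuspidal representations
$\sigma$ of $\GL_N(\A)$ such that $\sigma_\infty$ is spherical, $\sigma_2$ is an
unramified twist of $\varrho$, $\sigma_q$ has conductor $q$, and all other
$\sigma_p$ are unramified. We choose $\sigma\in\mathcal F_N(q)$ with probability
proportional to the harmonic weight
\begin{equation}\label{weight}
\frac{\mathsf w(\sigma_\infty)}{\operatorname{Res}_{s=1}L(s,\sigma\times\tilde\sigma)},
\qquad
\mathsf w(\sigma_\infty)=\frac{|\int W_\infty W_{\sigma_\infty}|^2}{\|W_{\sigma_\infty}\|^2}.
\end{equation}
Here $W_{\sigma_\infty}$ is the spherical Whittaker function, with its Kirillov
norm. The function $W_\infty\ne0$ is fixed and smooth, transforms like
$\overline{W_{\sigma_\infty}}$ under the unipotent group, the positive scalars and
$\mathrm O(N)$, and has compact support modulo these groups.

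For real $t$ let $\Xi_\pi(N,q,t)$ be the random configuration in $\CC$ formed by
the points
\[
\frac{m\log q}{2\pi i}\Big(\rho-\frac12-it\Big),\qquad L(\rho,\pi\times\sigma)=0,
\]
counted with multiplicity. A point is real exactly when $\rho$ is on the critical
line. The \emph{sine process} is the determinantal process on $\R$ with kernel
$\sin\pi(x-y)/\pi(x-y)$. Let $\operatorname{dist}$ be a metric for convergence in
law of configurations in $\CC$, with the vague topology.

\begin{theorem}\label{main}
For each large $N$ there is a set of primes $\cQ_N(\pi)$, containing all the
primes in infinitely many disjoint intervals $[Q,Q^2]$, such that
\[
\lim_{N\to\infty}\ \limsup_{\substack{q\to\infty\\ q\in\cQ_N(\pi)}}\
\sup_{|t|\le\log q}\ \operatorname{dist}\big(\Xi_\pi(N,q,t),\ \text{sine process}\big)=0.
\]
\end{theorem}

Let $\mathcal N(T)$ count the non-trivial zeroes of $L(s,\pi\times\sigma)$ with
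$|\Im\rho|\le T$, and let $\mathcal N_0(T)$ count those which are simple and on
the critical line.

\begin{theorem}\label{critical}
Let $\epsilon>0$, $N\ge N_0(\pi,\epsilon)$, and let $q\in\cQ_N(\pi)$ be
sufficiently large. Then, with probability at least $1-\epsilon$,
\[
\mathcal N_0(\log q)\ge(1-\epsilon)\,\mathcal N(\log q).
\]
\end{theorem}

In particular this is a density estimate for the entire open half-plane
$\Re(s)>1/2$.

\begin{corollary}\label{nonvan}
Under the same conditions, for each $|t|\le\log q$ we have
$L(\frac12+it,\pi\times\sigma)\neq0$ with probability at least $1-\epsilon$.
\end{corollary}

Different representations give independent zeroes.

\begin{theorem}\label{joint}
Let $\pi_1,\dots,\pi_k$ be distinct cuspidal representations such that
$\bigcap_j\cQ_N(\pi_j)$ is infinite for all large $N$. Along these sets, in the
sense of Theorem \ref{main}, the configurations $\Xi_{\pi_j}(N,q,t)$ converge
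jointly to $k$ independent sine processes. The hypothesis holds when the $\pi_j$
are twists of a single representation by Dirichlet characters.
\end{theorem}

\begin{remarks}
(i) These are statements about weighted families. They say nothing about an
individual $L$-function, and we give no rate of convergence in $N$.

(ii) A large prime $q$ is left out of $\cQ_N(\pi)$ only if some
$L(s,\pi\times\tau)$, with $\tau$ of bounded degree and small conductor, has a zero
of Landau--Siegel type at the scale $q$. If these $L$-functions have zero-free
regions of the classical shape without exceptional zeroes, then all large primes
may be taken. Some such restriction is to be expected, as exceptional zeroes
distort the spacing law \cite{CI}.
\end{remarks}

Farmer \cite{Fa} observed that mollifiers of arbitrary length would place almost
all zeroes on the line. For the classical mollifier, bounds of that strength imply
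the Riemann hypothesis \cite{BG}. We change both the family and the mollifier. In
rank $N$ the Hecke eigenvalues are orthogonal up to length $q$ (compare
\cite{Bl}). Beyond that length functional equations destroy orthogonality, as
Iwaniec and Li \cite{IL} found for $N=2$. We show that, up to any fixed power of
$q$ and for $N$ large, the only obstructions come from cuspidal representations
$\tau$ of bounded degree and small conductor. We then perturb the coefficients of
$\pi$ at large primes so that they become orthogonal, to very high accuracy, to
all these $\tau$ other than $\tilde\pi$. The log-free zero-density estimate shows
that the perturbation is small, so that the perturbed Euler product still gives a
mollifier.

Section 2 constructs the perturbed coefficients and Section 3 proves the
orthogonality lemma. In Section 4 we prove Theorem \ref{main} by studying ratios
of $L$-functions. Ratios were used in this way for random matrices by Chhaibi,
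Najnudel and Nikeghbali \cite{CNN}, and their connection with Giambelli's formula
is due to Borodin, Olshanski and Strahov \cite{BOS}. The remaining results are
deduced in Section 5.

\begin{notation}
We write $-\frac{L'}{L}(s,\tau)=\sum_n\Lambda(n)a_\tau(n)n^{-s}$, and similarly
for $\tau\times\tau'$. Zeroes are written $\rho=\beta+i\gamma$. The symbol $\E$
denotes the mean over $\mathcal F_N(q)$, and $\delta_x$ the unit mass at a real
number $x$.
\end{notation}

\section{Preliminaries}

In this section $R\ge m$ is fixed and $Y$ is large. The constants $C,c_i>0$ depend
only on $R$, and $C$ may change from line to line. Let $\cT$ be the set of cuspidal
representations of degree at most $R$ and analytic conductor at most $Y$. Put
$\kappa_R=1/(2R^2+2)$. The known bounds towards the Ramanujan conjecture
\cite{MS,Br} give, for $\tau,\tau'\in\cT$,
\begin{equation}\label{LRS}
|a_\tau(n)|\le Rn^{1/2-2\kappa_R},\qquad |a_{\tau\times\tau'}(n)|\le R^2n^{1-4\kappa_R},
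\end{equation}
and the trivial zeroes of $L(s,\tau\times\tau')$ have real part at most
$1-4\kappa_R$.

If $\Pi$ is an isobaric sum of unitary twists of cuspidal representations then
$a_{\Pi\times\tilde\Pi}(n)\ge0$ \cite[Lemma a]{HR}. Applying this to sums of copies
of $\Pi$ and of $\tau|\cdot|^{it}$ gives
\begin{equation}\label{CS}
|a_{\Pi\times\tilde\tau}(n)|^2\le a_{\Pi\times\tilde\Pi}(n)\,a_{\tau\times\tilde\tau}(n).
\end{equation}

For $\tau\in\cT$ let $\cZ_\tau$ be the multiset of zeroes of
$\prod_{\tau'\in\cT}L(s,\tau\times\tilde\tau')$ with $|\gamma|\le Y^2$. We put
$\lambda(\rho)=(1-\beta)\log Y$.

\begin{Lem}\label{known}
(a) $\#\cT\le Y^C$.

(b) For $0\le\lambda\le\log Y$ there are $O(e^{C\lambda})$ elements
$\rho\in\cZ_\tau$ with $\lambda(\rho)\le\lambda$.

(c) Every $\rho\in\cZ_\tau$ has $\lambda(\rho)\ge Y^{-C}$.

(d) If $|t|\le Y^3$ and $r\ge1/\log Y$, then $L(s,\tau\times\tilde\tau')$ has
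$O(r\log(Y(r+2)))$ zeroes within distance $r$ of $1+it$.
\end{Lem}

\begin{proof}
Parts (a) and (b) are in \cite[Section 1]{PT}; part (b) is their log-free
zero-density estimate. Part (c) is Brumley's zero-free region \cite{Br}. Part (d)
follows from \cite[Lemma 3.1]{ST} and \cite[Theorem 5.8]{IK}.
\end{proof}

We need a form of the Deuring--Heilbronn phenomenon. Its proof combines two
classical power-sum arguments.

\begin{Lem}[\bf Repulsion]\label{DH}
There are $c_0,c_1\in(0,1)$ with the following property. If $\rho_1\in\cZ_\tau$
and $\delta=\lambda(\rho_1)\le c_0$, then every other element of $\cZ_\tau$
satisfies $\lambda(\rho)\ge c_1\log(1/\delta)\ge2$.
\end{Lem}

\begin{proof}
Let $\rho_1=\beta_1+i\gamma_1$ be a zero of $L(s,\tau\times\tilde\tau')$, and put
$\Pi=\tau|\cdot|^{i\gamma_1}\boxplus\tau'$. For $\tau''\in\cT$ we have
\[
L(s,\Pi\times\tilde\tau'')=L(s+i\gamma_1,\tau\times\tilde\tau'')\,L(s,\tau'\times\tilde\tau'').
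\]
If $\tau''=\tau'$, match the pole of the second factor with the zero $\beta_1$ of
the first. If $\tau''=\tau$, match the pole of the first factor with the zero
$\bar\rho_1$ of the second. Every pole is then matched with a zero at distance
$1-\beta_1$. The same is therefore true of $L(s,\Pi\times\tilde\Pi)$. For any of
these functions, $k\ge2$ and $\Re(s)=1+\eta>1$, the Hadamard product gives
\begin{equation}\label{Tk}
T_k(s):=\eta^k\sum_n\frac{\Lambda(n)a(n)(\log n)^{k-1}}{(k-1)!\,n^s}
=-\sum_\omega\Big(\frac\eta{s-\omega}\Big)^k+O\Big(\frac{k(1-\beta_1)}\eta\Big),
\end{equation}
where $\omega$ runs over the unmatched zeroes.

By \cite[Theorem 4.2]{LMO}, if $z_1$ has the largest modulus among
$z_1,z_2,\dots$, then $\Re\sum z_n^j\ge|z_1|^j/8$ for some
$1\le j\le24\sum|z_n/z_1|$. Suppose that $L(s,\Pi\times\tilde\Pi)$ has an
unmatched zero $\omega_0$ with $|1-\omega_0|\le1$, and apply this to the numbers
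$(2-\omega)^{-2}$. Since $T_{2j}(2)\ge0$, we obtain
$(1+|1-\omega_0|)^{-2j}\ll j(1-\beta_1)$ for some $j\ll\log Y$. In view of Lemma
\ref{known}(c), all unmatched zeroes of $L(s,\Pi\times\tilde\Pi)$ thus satisfy
\begin{equation}\label{first}
|1-\omega|\log Y\ge c_2\log(1/\delta).
\end{equation}

Now suppose that another $\rho\in\cZ_\tau$ has
$\lambda:=\max(1,\lambda(\rho))\le c_1\log(1/\delta)$. It gives an unmatched zero
$\beta+i\gamma'$ of some $L(s,\Pi\times\tilde\tau'')$. Take $\eta=\lambda/\log Y$
and $s=1+\eta+i\gamma'$. By Lemma \ref{known}(d) there are $O(\lambda)$ zeroes with
$|s-\omega|\le200\eta$, and for $k\ge3$ the others contribute
$O(\lambda200^{-k})$ to \eqref{Tk}. The theorem of S\'os and Tur\'an
\cite[Lemma 4.1]{ST} states that $|z_1^k+\dots+z_n^k|\ge(|z_1|/50)^k$ for some
$k\in[M,2M]$, whenever $M\ge n$. Take $M=C_1\lambda$ with $C_1$ large. If $c_1$ is
small in terms of $C_1$, we find $|T_k(s)|\gg100^{-k}$ for some $k\in[M,2M]$.

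On the other hand, by \eqref{CS}, $|T_k(s)|^2$ is at most the product of the values
$T_k(1+\eta)$ for $\Pi\times\tilde\Pi$ and for $\tau''\times\tilde\tau''$. The
latter is $O(\lambda)$. If $c_1\le10^{-5}c_2$, the former is
$O(k\delta+\lambda10^{-5k})$ by \eqref{first}. Hence
$10^{-4k}\ll\lambda k\delta+\lambda^210^{-5k}$, which is false if $C_1$ is large
and $c_1$ is then small. Finally choose $c_0$ with $c_1\log(1/c_0)\ge2$.
\end{proof}

Call a zero \emph{exceptional} if $\lambda(\rho)<c_0/4$. Each $\cZ_\tau$ has at
most one. We put $\Delta_\tau=\lambda(\rho)$ if there is one, and
$\Delta_\tau=c_0/4$ otherwise. We call $Y$ \emph{regular} if $\cZ_\pi$, or
equivalently $\cZ_{\tilde\pi}$, has no exceptional zero. The next lemma follows
Maier's choice of good moduli \cite{Ma}.

\begin{Lem}\label{regular}
There are arbitrarily large $Y_0$ for which all $\rho\in\cZ_\pi$, formed with
$Y=Y_0$, have $\lambda(\rho)\ge c_0/2$. Every $Y\in[Y_0^{1/2},Y_0]$ is then regular.
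\end{Lem}

\begin{proof}
Let $d(Y)=\min_{\cZ_\pi}(1-\beta)$, a positive non-increasing step function.
Suppose that $d(Y)\log Y<c_0/2$ for all large $Y$. Then $d$ has arbitrarily large
jump points. At such a point both the old and the new minimising zero have
$\lambda(\rho)\le c_0/2$, contrary to Lemma \ref{DH}. The last assertion follows
from monotonicity.
\end{proof}

Fix a smooth probability density $w$ with compact support in $(1,2)$, and put
$\mathsf h(u)=u\sum_{k\ge1}w^{*k}(u)/k$. Then $\mathsf h$ is smooth, vanishes for
$u\le1$, and its convolution exponential satisfies
\begin{equation}\label{exph}
\exp_*\big(-\mathsf h(u)\,du/u\big)=\delta_0-w(u)\,du .
\end{equation}
The Laplace transform of $\mathsf h$ is $-\hat w'/(1-\hat w)$. It decays rapidly
on vertical lines, and in some half-plane $\Re(z)>-c$, $c>0$, its only pole is at
$0$, with residue $1$. Thus $\mathsf h-1$ and its derivatives decay exponentially.

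\begin{Lem}[\bf Perturbed coefficients]\label{sharp}
There is $B(R)$ with the following property. Let $j\ge B(R)$, let $Y$ be regular
and large in terms of $j$, and let $B(R)\log Y\le\log Y_1\le Y/2$. Then there are
numbers $a^\sharp(n)\ll n^{1/2-\kappa_R}$, supported on the powers
$n\ge Y_1^{1/2}$ of primes $p>Y$, such that
\begin{equation}\label{close}
\sum_{n\ge2}\frac{\Lambda(n)}{n\log n}
\Big|a^\sharp(n)-\mathsf h\Big(\frac{\log n}{\log Y_1}\Big)a_\pi(n)\Big|^2\le\frac1R
\end{equation}
and
\begin{equation}\label{exact}
\sum_n\frac{\Lambda(n)}na^\sharp(n)a_\tau(n)\phi(\log n)
=1_{\tau=\tilde\pi}\int\mathsf h\Big(\frac u{\log Y_1}\Big)\phi(u)\,du+O_j(Y^{1-j/2}).
\end{equation}
The latter holds for all $\tau\in\cT$ and all smooth $\phi$ which vanish for
$u\ge Y-2$ and satisfy $|\phi^{(i)}|\le Y^i$ for $0\le i\le j$.
\end{Lem}

\begin{proof}
Put $I=(\frac12\log Y_1,Y)$. Let $\nu$ be the measure giving mass $\Lambda(n)/n$ to
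each power $n$ of a prime $p>Y$. For $u\in I$ define the Hermitian matrix
\[
G_{\tau\tau'}(u)=1_{\tau=\tau'}-\sum_{L(\rho,\tau\times\tilde\tau')=0,\ |\gamma|\le Y^2}e^{(\rho-1)u}.
\]
The non-exceptional elements of $\cZ_\tau$ have
$\lambda(\rho)\gg\log(1/\Delta_\tau)$. If $B(R)$ is large, Lemma \ref{known}
therefore gives
\begin{equation}\label{row}
\sum_{\rho\in\cZ_\tau\text{ non-exceptional}}e^{(\beta-1)u}
\le\Delta_\tau e^{-c_3u/\log Y}\le\Delta_\tau/2 .
\end{equation}
An exceptional zero contributes at most $e^{-2\Delta_\tau}\le1-\Delta_\tau$. By
diagonal dominance, $G(u)\ge\frac12\operatorname{diag}(\Delta_\tau)$.

For $f=(f_\tau)\in C_c^\infty(I)^{\cT}$ put
$Af(n)=\sum_\tau f_\tau(\log n)a_\tau(n)$ and
\[
\|f\|_*=\|f\|_2+Y^{-3j/2}\|f^{(j)}\|_2,\qquad
\|f\|_A^2=\|Af\|^2_{L^2(\nu)}+Y^{-3j}\|f^{(j)}\|_2^2 .
\]
Then $\|f^{(i)}\|_2\le Y^{3i/2}\|f\|_*$ for $i\le j$, and
$\|f\|_\infty\le Y\|f\|_*$. For $F\in C_c^\infty(I)$ the explicit formula reads
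\[
\int a_\tau\overline{a_{\tau'}}\,F(\log n)\,d\nu
=\int G_{\tau\tau'}F\,du+O\big(Y^2Y_1^{-2\kappa_R}\|F\|_\infty+Y^{3-2j}\|F^{(j)}\|_1\big).
\]
The first error accounts for the powers of primes $p\le Y$, by \eqref{LRS}, and the
second for the zeroes with $|\gamma|>Y^2$. Taking $F=f_\tau\overline{f_{\tau'}}$
and summing, we get
\[
\|Af\|_{L^2(\nu)}^2\ge\tfrac12\|\Delta^{1/2}f\|_2^2-Y^{-C'}\|f\|_*^2,
\]
where $C'$ is as large as we please if $B(R)$ is large. Since
$\Delta_\tau\ge Y^{-C}$, it follows that
\begin{equation}\label{coercive}
\|\Delta^{1/2}f\|_2\ll\|f\|_A,\qquad\|f\|_*\le Y^C\|f\|_A .
\end{equation}

Write $\mathsf h_1(u)=\mathsf h(u/\log Y_1)$ and consider the functional
\[
\ell(f)=\int a_\pi\,A(\mathsf h_1f)\,d\nu-\int\mathsf h_1f_{\tilde\pi}\,du .
\]
As $Y$ is regular, the numbers $E_\tau=|G_{\tau\tilde\pi}-1_{\tau=\tilde\pi}|$
involve no exceptional zero. By \eqref{row}, both $E_\tau/\Delta_\tau$ and
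$\sum_\tau E_\tau$ are at most $e^{-c_3u/\log Y}$. The explicit formula, Cauchy's
inequality and \eqref{coercive} now give $\ell(f)\ll(\log Y)^{1/2}\|f\|_A$. So
$\ell$ is the inner product with an element $f_0$ of the completion, and
$\|f_0\|_A^2\ll\log Y$.

Choose $\chi\in C_c^\infty(I)$, with bounded derivatives and $0\le\chi\le1$, which
equals $1$ on $[\log Y_1,Y-2]$. On the support of $\nu$ put
\[
a^\sharp(n)=\mathsf h_1(\log n)a_\pi(n)-\chi(\log n)\overline{Af_0(n)}.
\]
Applying $\ell$ to the vector with $\chi\phi$ in the position $\tau$ gives
\eqref{exact}. The sum in \eqref{close} is
$\ll\log Y/\log Y_1+YY_1^{-4\kappa_R}$. Lastly, \eqref{coercive} and \eqref{LRS}
give $|Af_0(n)|\le Y^Cn^{1/2-2\kappa_R}$. These bounds suffice when $B(R)$ is large.
\end{proof}

\section{The orthogonality lemma}

We now let $R=R(N)$ tend to infinity so slowly that $R\le N^{1/8}$ and
$B(R)\le N^{1/4}$, and set
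\[
Y=q^{N^{-1/2}},\qquad Y_1=q^{N^{-1/4}},\qquad Y_2=q^{N^{-1/8}}.
\]
We define $\cQ_N(\pi)$ to be the set of primes $q$ for which $Y$ is regular. By
Lemma \ref{regular} it has the property stated in Theorem \ref{main}.

Implied constants may now depend on $N$ and $\pi$, and $q$ is large in terms of
$N$. A quantity is \emph{negligible} if it is $O(q^{-A})$, where $A$ can be
prescribed in terms of $N$. We choose $j=j(N)$ in Lemma \ref{sharp} so that the
error in \eqref{exact} is negligible. This is legitimate because none of the
exponents in the bounds $q^{O(1)}$ below depends on $j$.

Let $\mathcal H$ be the ring of polynomials in variables $X_n$, indexed by the odd
prime powers. The \emph{length} of a monomial is the product of its indices, with
multiplicity. The length of a polynomial is the greatest length of its monomials.
For $a\in\mathcal H$ let $a(\sigma)$ be the value at $X_n=a_\sigma(n)$. In the
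\emph{random model} we put instead $X_{p^i}=\operatorname{tr}U_p^i$, where the
$U_p$ are independent and Haar distributed in $\mathrm U(N)$. We write
$\langle a,b\rangle$ and $\|a\|$ for the inner product and norm in this model. The
products $s_\lambda=\prod_ps_{\lambda_p}(U_p)$ of Schur functions with at most $N$
rows are orthonormal.

Let $c\le Y$ be a multiple of $2q_\pi$. Let $\tau_1,\tau_2,\dots\in\cT$ be
unramified outside $c$, with total degree $r\le R$, and let $|z_i|\le Y$,
$|\Re z_i|\le R$. These data define a \emph{shift of rank $r$}, namely the
substitution
\[
X_n\longmapsto X_n+[n]\sum_ia_{\tau_i}(n)n^{-z_i}\qquad\text{for }(n,c)=1 .
\]
Here $[n]$ is a formal marker, with $[n][n']=[nn']$. We write the result of
shifting $a$ as $\sum_ka_k[k]$, where $a_k\in\mathcal H$.

Fix an integer $\theta\ge1$ and $0<\delta,\kappa<1$. We call $a$
\emph{admissible} if it has length at most $q^\theta$, its coefficients are
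$O(q^N)$, and the following hold.

(i) For every shift of rank $r$, every $K\ge q^{r(1-\delta)}$ and every fixed
$\phi\in C_c^\infty(0,\infty)$, the coefficients of $\sum_k\phi(k/K)a_k$ are
negligible.

(ii) For every $c\le Y$ we have $\|a^c\|\ll q^{-\kappa}$. Here $a^c$ is the sum of
those terms of $a$ whose length has a divisor $d\mid c^\infty$ with $d>q^{\delta/4}$.

\begin{Lem}[\bf Orthogonality]\label{orth}
Let $N\ge N_0(\theta,\delta,\kappa)$. Uniformly for admissible $a$ we have
\[
\E|a(\sigma)|^2=\|a\|^2+o(1+\|a\|^2)\qquad(q\to\infty).
\]
\end{Lem}

\subsection{Poincar\'e series}
Let $G=\GL_N$. Let $\mathsf N$ be the upper unipotent group, $\psi$ its standard
generic character, and $\mathsf P$ the stabiliser of the row vector
$v=(0,\dots,0,1)$. Functions and integrals on $G(\A)$ are taken modulo the positive
scalars.

Let $W_2\neq0$ be the complex conjugate of a Whittaker function of $\varrho$,
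restricted to one value of $|\det|$. It has compact support modulo
$\mathsf N(\Q_2)$ and is invariant under a principal congruence subgroup, of level
$2^e$ say. After translating by a scalar we may suppose that $vg\in\Z_2^N$ on its
support. For odd $p$ and $t_\lambda=\operatorname{diag}(p^{\lambda_i})$ let
$W_{p,\lambda}$ be supported on $\mathsf N(\Q_p)t_\lambda G(\Z_p)$, with
$W_{p,\lambda}(nt_\lambda k)=\bar\psi(n)\delta_B^{1/2}(t_\lambda)$; here $\delta_B$
is the modulus character. If $a=\sum\alpha_\lambda s_\lambda$ in the random model,
put
\[
W_a=W_\infty W_2\sum_\lambda\alpha_\lambda\prod_pW_{p,\lambda_p},\qquad
F_a(g)=\sum_{\gamma\in\mathsf N(\Q)\backslash\mathsf P(\Q)}W_a(\gamma g).
\]
Let $F_a^q$ be the restriction of $F_a$ to the set where $vg_q\equiv v\pmod q$, and
put
\[
\Theta_a(g)=\sum_{\gamma\in\mathsf P(\Q)\backslash G(\Q)}F_a^q(\gamma g).
\]
To $g=g_\infty g_f$ we attach the lattice
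$\Lambda_g=\{x\in\Q^N:xg_f\in\hat\Z^N\}$ with the norm $|xg_\infty|$, scaled so
that $|v|=1$. For polynomials of length at most $q^\theta$ we have the following
five facts.

\smallskip
(P1) With a suitable normalisation of the measure on
$\mathsf P(\Q)\backslash G(\A)$, we have $\|F_a^q\|=\|a\|$. This follows from
$N-1$ successive applications of Parseval's identity, as in the usual Fourier
expansion on $\mathsf P$ \cite{Co}.

(P2) All proper constant terms of $\Theta_a$ vanish. So does the constant term of
$F_a$ along any unipotent radical contained in $\mathsf P$. Indeed $W_2$ is
annihilated by averaging over a large compact subgroup of any non-trivial
unipotent radical.

(P3) We have $F_{ab}=T_aF_b$, where $T_a$ is the Hecke operator with Satake
transform $a$. The $i$th elementary symmetric function at $p$ acts as
$p^{-i(N-i)/2}$ times the sum over sublattices with quotient $(\Z/p)^i$, and on the
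$W_{p,\lambda}$ this action is Pieri's rule.

(P4) If $F_b(g)\ne0$ and $b$ has length $d$, then $v\in\Lambda_g$, and $\Lambda_g$
contains, with index at most $d$, a lattice from a fixed compact set. This is clear
for $b=1$ and follows from (P3) in general. Hence all successive minima of
$\Lambda_g$ are $O(1)$, at most $2\theta+1$ of them are below $q^{-1/2}$, and
every sublattice, of any rank, has covolume $\gg1/d$. Counting lattice vectors
shows that $F_a$, $\Theta_a$ and their archimedean derivatives are $q^{O(1)}$ when
the coefficients of $a$ are $O(q^N)$.

(P5) We have $\|\Theta_a\|^2=(1+o(1))\E|a(\sigma)|^2+O(q^{4\theta-N}\|a\|^2)$.

\smallskip
To prove (P5), write $\|\Theta_a\|^2=\sum_\varphi|\int\Theta_a\varphi|^2$, summed
over an orthonormal basis of cusp forms, and unfold. The representations which
occur are those in $\mathcal F_N(q)$, and those which satisfy the same conditions
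except that they are unramified at $q$. For the first kind the formulae for
unramified Whittaker functions and for newvectors \cite{Mi} give
$\int\Theta_a\varphi=a(\sigma)\int\Theta_1\varphi$. By Rankin--Selberg theory
\cite[Section 4]{LM}, $\|\varphi\|^2$ is a constant multiple of the residue of the
partial $L$-function of $\sigma\times\tilde\sigma$ times the local Kirillov norms
at $2,q,\infty$. The factors at $2$ are constant on the family, and those at $q$
are $1+o(1)$ by the bounds towards Ramanujan. This gives the weights
\eqref{weight}. For the second kind, the squared local integral at $q$ contains the
square of the volume $\asymp q^{-N}$ of the level subgroup, while the normalisation
in (P1) removes only one such factor. The total weight of these representations is
bounded independently of $q$. Estimating the Hecke eigenvalues trivially, and the
Whittaker values at $q$ by the Kirillov norm, gives the error term. Finally the
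constant of proportionality is found by taking $a=1$, for which $\|\Theta_1\|=1$ by
\eqref{unfold} below.

\begin{Lem}\label{flat}
Let $V_0\subset\Q^n$ be a subspace and $U=1+\operatorname{Hom}(\Q^n/V_0,V_0)$. Let
$\Phi$ be a function on $U(\Q)\backslash\GL_n(\A)/K_f$, with $K_f$ compact and open,
whose archimedean derivatives of order $i$ are $O_i(q^{O(1)}H_0^i)$. Suppose that
$\operatorname{Hom}(\Q^n/V_0,V_0)$ is spanned by maps $u$ with
$1+u\in g_fK_fg_f^{-1}$, whose operator norms on $\Lambda_g$ are
$O(q^{-\epsilon}/H_0)$ for a fixed $\epsilon>0$. Then $\Phi(g)$ differs negligibly
from its constant term along $U$.
\end{Lem}

\begin{proof}
The function $u\mapsto\Phi(ug)$ lives on a real torus whose non-zero frequencies
have norm $\gg q^\epsilon H_0$. Integrate by parts in its Fourier coefficients.
\end{proof}

We apply this at gaps in the successive minima. Suppose that the minima of
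$\Lambda$ jump from at most $\ell$ to at least $\ell'\ge q^\epsilon\ell$, and let
$V_0$ be spanned by the vectors of length at most $\ell$. By Mahler's transference
theorem, $V_0^\perp$ is then spanned by vectors of the dual lattice $\Lambda^*$ of
length $O(1/\ell')$.

\subsection{Proof of Lemma \ref{orth}}
Put $H=q^{4\theta/N}$. For large $N$ every power $H^{O_\theta(1)}$ that occurs
below is less than $Y$. Throughout, $g$ lies in the support of $F_a^q$ and
$\Lambda=\Lambda_g$.

The terms of $\Theta_a(g)$ correspond to vectors $v'=v\gamma\in v+q\Lambda$. By
(P4) the covolume of $\Lambda$ is $\ll1$ and $\gg q^{-\theta}|v'|^N$, so
$|v'|\le H$. Let $\mathcal C$ be the set of $g$ for which $\Lambda$ has a non-zero
vector of length at most $q^{-1+\delta/8}$. Off $\mathcal C$ only $v'=v$ occurs.
Unfolding therefore gives
\begin{equation}\label{unfold}
\|\Theta_a\|^2=\|a\|^2-\int_{\mathcal C}|F_a^q|^2+\int_{\mathcal C}F_a^q\,\overline{\Theta_a}.
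\end{equation}

\emph{Step 1. The value $F_a(g)$ is negligible unless there is $\xi\in\Lambda^*$
with $|\xi|\le H$ and $\xi(v)\neq0$.}

The first minimum of $\Lambda^*$ is $O(H^{1/4})$. Choose $\ell\in[H^{1/2},H]$ so
that $\Lambda^*$ has no minimum in $(\ell,\ell H^{1/4N}]$. Let $V_1\neq\Q^N$ be the
common kernel of the vectors of $\Lambda^*$ of length at most $\ell$. If there is
no $\xi$ then $v\in V_1$, so the unipotent radical attached to $V_1$ lies in
$\mathsf P$. The claim follows from Lemma \ref{flat} and (P2).

Let $\mathcal C'$ be the part of $\mathcal C$ on which $\xi$ exists.

\emph{Step 2. If $g\in\mathcal C'$ and $c=2q_\pi|\xi(v)|$, then
$F_a(g)-F_{a^c}(g)$ is negligible.}

After translating by $\mathsf P(\Q)$ we may suppose that
$\Lambda\cap\ker\xi=\Z^{N-1}\times0$. Then $\Z^N\subset\Lambda\subset c^{-1}\Z^N$.
Write $g_\infty=\operatorname{diag}(h_\infty,1)g'$, where the first $N-1$ rows of
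$g'$ are orthonormal. The last row is a unit vector at distance at least $1/H$ from
their span. For $b\in\mathcal H$ define
\[
\Phi_b(h)=F_b\big(\operatorname{diag}(h,1)g'g_f\big),\qquad
h\in\GL_{N-1}(\Q)\backslash\GL_{N-1}(\A).
\]
This function is unramified outside $c$, has principal level $2^ec$, and has
derivatives $O_i(q^{O(1)}H^i)$. Also $F_b(g)=\Phi_b(h_\infty)$.

Write $a-a^c=\sum_bb\,a_{(b)}$. Here $b$ runs over monomials of length at most
$q^{\delta/4}$ involving only primes dividing $c$, and $a_{(b)}$ involves only the
other primes. At $p\nmid c$, a sublattice containing $v$ is the direct sum of
$\Z_pv$ and its intersection with $\ker\xi$. So by (P3) the function
$\Phi_{ba_{(b)}}$ is obtained from $\Phi_b$ by a Hecke operator of $\GL_{N-1}$. Its
Satake transform is $a_{(b)}$ evaluated at
$(p^{-1/2}x_1,\dots,p^{-1/2}x_{N-1},0)$ for each $p$.

By (P4) there is $\ell\in[q^{-1+\delta/8},q^{-1+\delta/4}]$ such that $\Lambda$ has
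no minimum in $(\ell,\ell H^3]$. The vectors of length at most $\ell$ span a
subspace $V_0\subset\ker\xi$ of dimension $1\le r\le2\theta+1$. By Lemma \ref{flat}
we may replace $\Phi_{ba_{(b)}}(h_\infty)$ by its constant term along the parabolic
subgroup of $\GL_{N-1}$ which stabilises $V_0$.

On constant terms the Hecke operator acts through the Levi subgroup
$\GL_r\times\GL_{N-1-r}$. Each power sum $X_n$ becomes the sum of the power sums of
the two factors, multiplied by fixed real powers of $n$. Expand in monomials in the
variables of the second factor. We are left with $q^{O(1)}$ expressions
\[
\sum_kk^{\alpha}(T_k\Psi)(h_0),
\]
with coefficients $q^{O(1)}$ and a fixed real $\alpha$. Here $\Psi$ is the
restriction to $\GL_r$ of a translate of the constant term of $\Phi_b$, and $h_0$
corresponds to $\Lambda_0=\Lambda\cap V_0$. The operator $T_k$ is a Hecke operator
supported on sublattices of index $k$, and $(k,c)=1$.

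The lattice $\Lambda_0$ has covolume at most $q^{-r(1-\delta/4)}$. By (P4), $\Psi$
vanishes unless its lattice has covolume $\gg q^{-\delta/4}$. So only
$k\gg q^{r(1-\delta/2)}$ contribute. After a smooth dyadic partition it suffices to
show that $T\Psi(h_0)$ is negligible, where $T=\sum_k\phi(k/K)T_k$ and
$K\ge q^{r(1-\delta)}$.

We may cut $\Psi$ off smoothly in $|\det|$. Its derivatives of order $i$ then have
norm $O_i(q^{O(1)}H^i)$ in $L^2(\GL_r(\Q)\backslash\GL_r(\A))$. This space is a
direct integral of constituents of representations induced from
$\tau_1|\det|^{z_1}\otimes\tau_2|\det|^{z_2}\otimes\cdots$, with $\tau_i$ cuspidal
and $|\Re z_i|\le r/2$ \cite{MW}. The derivative bounds show that the constituents
with infinitesimal character larger than $H^2$ contribute negligibly. A generic
representation of $\GL_n(\Q_p)$ with a vector of principal level $p^i$ has
conductor dividing $p^{ni}$ \cite{MY}. So in the remaining constituents the
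$\tau_i$ have analytic conductor $H^{O_\theta(1)}\le Y$, and $|z_i|\le Y$.

On such a constituent the eigenvalue of $T$ is a coefficient of
$\sum_k\phi(k/K)a_k$, for the shift defined by these data or by their duals. It is
negligible by (i). Thus $T\Psi$ and its derivatives of bounded order have
negligible $L^2$ norms. The injectivity radius at $h_0$ and the volume of the level
subgroup are $q^{-O(1)}$, so Sobolev's inequality completes Step 2.

The set $\mathcal C$ and all the $F_b$ are invariant under $G(\Z_q)$. Steps 1 and
2, together with (P1) and (ii), give
\begin{equation}\label{mass}
\int_{\mathcal C}|F_a^q|^2\ll\sum_{c\le Y}\|a^c\|^2+q^{-2}\ll Yq^{-2\kappa}.
\end{equation}

\emph{Step 3. We have $\int_{\mathcal C'}|\Theta_a|^2\ll Y\|\Theta_a\|^2+1$.}

Suppose first that $g\in\mathcal C'$ and that $\Lambda$ has a non-zero vector
shorter than $q^{-1}H^{-6\theta-9}$. Then there is $\ell\le q^{-1}H^{-3}$, at least
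as large as the first minimum, with no minimum in $(\ell,\ell H^3]$. Let $V_0$ be
the corresponding subspace, and let $\xi'\in\Lambda^*$ run over vectors of length
$O(\ell^{-1}H^{-3})$ spanning $V_0^\perp$. The forms
\[
q\xi,\qquad \xi(v)\xi'-\xi'(v)\xi
\]
also span $V_0^\perp$. They have length $O(\ell^{-1}H^{-2})$ and their values at
$v$ are divisible by $q$. So Lemma \ref{flat} applies to $\Theta_a$, and
$\Theta_a(g)$ is negligible by (P2).

For the other $g\in\mathcal C'$ the number of $v'\in v+q\Lambda$ with $|v'|\le H$
is $H^{O_\theta(1)}\le Y$, by (P4). Hence the map from the set of these points to
$G(\Q)\backslash G(\A)$ is at most $Y$-to-one. This proves Step 3.

Inserting \eqref{mass} and Steps 1 and 3 in \eqref{unfold}, we obtain
\[
\|\Theta_a\|^2=\|a\|^2+O\big(Yq^{-\kappa}(1+\|\Theta_a\|)\big).
\]
As $Y\le q^{\kappa/2}$ for large $N$, the lemma follows from (P5). \qed

\begin{Lem}\label{arch}
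For large $q$ there is an event $\cE$ of probability at least $1-1/N$ on which the
parameters $\mu_i$ of $\sigma_\infty$ satisfy $\mu_i=O(1)$ and
$|\Re\mu_i|\le1/(2m^2+2)$.
\end{Lem}

\begin{proof}
Replace $W_\infty$ by its image under a fixed invariant differential operator, or a
fixed compactly supported spherical convolution operator, with eigenvalue
$\hat f(\mu)$. For $a=1$ and large $q$ the set $\mathcal C$ is empty, and
\eqref{unfold} gives $\E|\hat f(\mu)|^2\ll1$. For the Laplacian this shows that the
$\mu_i$ are bounded in probability.

As $\mathsf N(\R)$ is amenable, $L^2(\mathsf N(\R)\backslash G(\R),\bar\psi)$ is
tempered. For a convolution operator we therefore have
$\limsup_q\E|\hat f|^2\le\sup|\hat f|^2$, the supremum being over tempered $\mu$.
Given a non-tempered unitary parameter $\mu_0$, choose $f$ for which
$|\hat f(\mu_0)|$ exceeds this supremum. Taking powers of $f$, we see that a
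neighbourhood of $\mu_0$ has probability tending to $0$. The lemma follows by
compactness.
\end{proof}

\section{Proof of the sine process theorem}

\subsection{Basic set up}
Let $q\in\cQ_N(\pi)$, $|t|\le\log q$, $s_0=\frac12+it$ and $\cL=m\log q$. In this
section an arrow denotes the limit in Theorem \ref{main}, with $q\to\infty$ first,
uniformly in $t$, and then $N\to\infty$. Test functions do not depend on $N$. Put
\[
Z(x)=L(s_0+x/\cL,\pi\times\sigma).
\]
We define Dirichlet series with coefficients in $\mathcal H$ by
\[
\bL(s)=\exp\sum_n\frac{\Lambda(n)a_\pi(n)X_n}{n^s\log n},\qquad
\bG(s)=\exp\Big(-\sum_n\frac{\Lambda(n)a^\sharp(n)X_n}{n^s\log n}\Big),\qquad
\bK=\frac1{\bL\bG}.
\]
At $\sigma$ the series $\bL(s)$ becomes $L(s,\pi\times\sigma)$, since the Euler
factor at $2$ is $1$ and at every other prime $\pi$ or $\sigma$ is unramified. Fix
$\omega\in C_c^\infty(-1,1)$ with $\omega(0)=1$. Our mollifier is
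\[
\bM(s)=\bG(s)\sum_d\omega\Big(\frac{\log d}{\log Y_2}\Big)\frac{\bK_d}{d^s},
\]
where subscripts denote Dirichlet coefficients.

Let $f(u,v)$ be a smooth function whose support meets a neighbourhood of the
quadrant $u,v\ge0$ in a bounded set. We put
\[
S[f]=\sum_{d,k}\frac{\bL_d\bM_k}{(dk)^{s_0}}
f\Big(\frac{\log d}\cL,\frac{\log k}\cL\Big)\in\mathcal H,
\qquad Df=(\partial_v-\partial_u)f .
\]
The constant term of $S[f]$ is $f(0,0)$. For $\phi\in C_c^\infty(0,1)$ and
$\psi\in C_c^\infty(0,\infty)$ we put
\[
\mathsf H[\phi,\psi]=S[f],\qquad f(u,v)=\int_0^\infty\phi(u+r)\psi(v-r)\,dr .
\]
For this $f$ we have $Df=\phi(u)\psi(v)$ and $f(0,0)=0$. The polynomials
$\mathsf H$ play the part of Schur functions of hook shape.

\subsection{The random model}
Abbreviate $\bL\{x\}=\bL(s_0+x/\cL)$ and $\bM\{y\}=\bM(s_0+y/\cL)$.

\begin{Lem}\label{model}
If all the variables have real part at least $1$, then
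\begin{equation}\label{kernel}
\Big\langle\prod_{i\le n}\bL\{x_i\}\bM\{y_i\},\prod_{k\le n'}\bL\{x'_k\}\bM\{y'_k\}\Big\rangle
\longrightarrow
\prod_{i,k}\frac{(x_i+\bar y'_k)(y_i+\bar x'_k)}{(x_i+\bar x'_k)(y_i+\bar y'_k)}.
\end{equation}
The left-hand side is bounded by a polynomial in the moduli of the variables which
is independent of $N$, $t$ and large $q$.
\end{Lem}

\begin{proof}
As is usual with smooth sieve weights, write
$\omega(u)=\int\hat\omega(\xi)e^{-(1+i\xi)u}d\xi$. The first product becomes an
integral, against $\prod\hat\omega(\xi_i)$, of
$\exp\sum_l\Lambda(l)b(l)X_l/(l^{s_0}\log l)$, where
\[
b(l)=a_\pi(l)\sum_i\big(l^{-x_i/\cL}-l^{-y_i/\cL}\big)
+\big(a_\pi(l)-a^\sharp(l)\big)\sum_il^{-y_i/\cL}\big(1-l^{-(1+i\xi_i)/\log Y_2}\big).
\]
Put $(b,b')=\sum_l\Lambda(l)b(l)\overline{b'(l)}/(l\log l)$. If all Schur functions
are declared orthonormal, the inner product of two such exponentials is
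$\exp(b,b')$ \cite[I.4]{Mac}. The random model discards the partitions with more
than $N$ rows. In particular the squared norm in the model is at most $\exp(b,b)$.

For fixed values of the variables we have
$b(l)\ll l^{1/2-\kappa_R}\log l/\log q$. By Rankin's trick the discarded terms have
squared norm
\[
\ll\exp(b,b)\,(\log q)^{-2}\sum_pp^{-\kappa_RN},
\]
and the last sum converges. It remains to evaluate $(b,b')$.

Let $b_1$ and $b_2$ be the two summands of $b$. The simple pole of
$L(s,\pi\times\tilde\pi)$ at $s=1$ shows that $\exp(b_1,b_1')$ tends to the
right-hand side of \eqref{kernel}. It also gives
$\sum_{l\le X}\Lambda(l)|a_\pi(l)|^2/l\ll_\pi\log X$, and hence
$(b_1,b_1)\ll\log(2+\sum|x_i|+\sum|y_i|)$. By the same bound, \eqref{close} and the
exponential decay of $1-\mathsf h$,
\[
(b_2,b_2)\ll\frac1R+\sum_i\log\Big(1+|1+i\xi_i|\frac{\log Y_1}{\log Y_2}\Big).
\]
These two implied constants are independent of $N$, and the last expression tends
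to $0$. Since $\int\hat\omega=1$, dominated convergence completes the proof.
\end{proof}

Write $f(u,v)$ as an integral of $e^{-xu-yv}$ over $\Re(x)=2$, $\Re(y)=1$. For
$n=n'=1$ the limit in \eqref{kernel} equals
$1+(x-y)(\bar x'-\bar y')/((x+\bar x')(y+\bar y'))$. Hence
\begin{equation}\label{one}
\|S[f]-f(0,0)\|^2\longrightarrow\int_0^\infty\!\!\int_0^\infty|Df|^2 .
\end{equation}
Let $S^*[f]$ be defined like $S[f]$, but with $\bL_dd^{-s_0}$ replaced by its
complex conjugate. When its square is expanded the two factors $\bL$ change places,
and the kernel becomes $(x+y)(\bar x'+\bar y')/((x+\bar x')(y+\bar y'))$. Hence
\begin{equation}\label{mixed}
\|S^*[f]\|^2\longrightarrow\int_0^\infty\!\!\int_0^\infty|(\partial_u+\partial_v)f|^2 .
\end{equation}
Finally, for determinants of sizes $n,n'\ge0$,
\begin{equation}\label{dets}
\big\langle\det\mathsf H[\phi_i,\psi_k],\ \det\mathsf H[\phi'_i,\psi'_k]\big\rangle
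\longrightarrow1_{n=n'}\det\Big(\int\phi_i\bar\phi'_k\Big)\det\Big(\int\psi_i\bar\psi'_k\Big).
\end{equation}
To see this, note that the first determinant is the integral of
$\det(1/(x_i-y_k))\prod\bL\{x_i\}\bM\{y_i\}$ against the Laplace transforms of the
$\phi_i$ and $\psi_k$. By Cauchy's formula, the product of the two Cauchy
determinants and the limit in \eqref{kernel} is the Cauchy determinant formed from
$(x,-\bar y')$ and $(y,-\bar x')$. Any term in its expansion which contains a
factor $1/(x_i-y_k)$ integrates to zero, because
$\int_0^\infty\phi_i(r)\psi_k(-r)\,dr=0$. The same holds for the primed variables.
What remains is $1_{n=n'}\det(1/(x_i+\bar x_k'))\det(1/(y_i+\bar y_k'))$, which
gives \eqref{dets}.

\subsection{Application of the orthogonality lemma}

\begin{Lem}\label{adm}
The following polynomials are admissible for some $\theta$, every sufficiently
small $\delta$, some $\kappa=\kappa(\delta,m)$ and all large $N$:

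(a) $S[f]$, if $Df$ vanishes for $u\ge3/4$;

(b) $\det\mathsf H[\phi_i,\psi_k]$.

\noindent For test functions of fixed support this holds uniformly on bounded
subsets of $C^s$, for some $s=s(N)$.
\end{Lem}

\begin{proof}
The bounds on the length and the coefficients are clear. For (ii), multiply $X_l$
by $l^{\kappa'}$ whenever $l\mid c^\infty$, where $\kappa'=1/(2m^2+2)$. By
\eqref{LRS} for $\pi$, and since $a^\sharp$ vanishes at these $l$, this changes the
Euler products in Lemma \ref{model} by a bounded factor at each $p\mid c$. The
resulting polynomial has norm $q^{o(1)}$. Terms of different lengths are
orthogonal, so $\|a^c\|\le q^{-\kappa'\delta/4+o(1)}$.

We turn to (i), with $\delta$ so small that $Df$, or each $\phi_i$, vanishes for
$u\ge1-2\delta$. A shift multiplies $\bL(s)$ and $\bG(s)$ by the products over $i$
of
\[
\sum_k\lambda_i(k)[k]k^{-s-z_i}\qquad\text{and}\qquad\sum_k\mu_i(k)[k]k^{-s-z_i}
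\]
respectively. Here $\sum\lambda_i(k)k^{-s}$ is $L(s,\pi\times\tau_i)$ without its
Euler factors at $p\mid c$, and
\[
\sum_k\frac{\mu_i(k)}{k^s}=\exp\Big(-\sum_l\frac{\Lambda(l)a^\sharp(l)a_{\tau_i}(l)}{l^s\log l}\Big).
\]
Consider the measures
\[
\alpha_i=\sum_k\frac{\lambda_i(k)}k\,\delta_{\log k},\qquad
\beta_i=\sum_k\frac{\mu_i(k)}k\,\delta_{\log k}.
\]
Each coefficient in (i) is a sum of $q^{O(1)}$ integrals against products of copies
of these measures. The integrands have derivatives of order $i$ of size
$q^{O(1)}Y^i$, and they vanish when any variable exceeds $\theta\log q$. At
negligible cost we may make the following replacements, one variable at a time.

First, by \eqref{exact} and \eqref{exph}, we replace $\beta_i$ by $\delta_0$ if
$\tau_i\ne\tilde\pi$, and by a measure of total mass zero on $[0,2\log Y_1]$ if
$\tau_i=\tilde\pi$. Only boundedly many terms of the exponential series are
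involved here.

Second, split $\alpha_i$ smoothly at $\log Y_1$. In the upper part we move the
Mellin integral far to the left and use the functional equation. The conductor, the
missing Euler factors and the oscillation cost a power of $Y$ which is less than
$Y_1^{1/2}$ for each unit of the displacement. So the upper part may be replaced by
Lebesgue measure, suitably cut off, times the residue at $s=1$. This residue is
zero unless $\tau_i=\tilde\pi$.

Call a distribution \emph{short} if it is supported in $[0,2\log Y_1]$. If
$\tau_i\ne\tilde\pi$, both new measures are short. If $\tau_i=\tilde\pi$, the new
$\alpha_i$ is the primitive of a short distribution and the new $\beta_i$ is the
derivative of one. Let the second case occur for $i=1,\dots,l$, so that $lm\le r$.

Regard the shifted $\bL$ and $\bM$, weighted as in $S[f]$, as $\mathcal H$-valued
distributions in $(u,w)$ and $(v,w)$. Here $w$ is the logarithm of the marker
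divided by $\cL$, and products are convolutions in $w$. By what we have shown,
these distributions are the last terms $A_l$, $B_l$ of sequences satisfying
\[
(\partial_u+\partial_w+\zeta_i)A_i=A_{i-1},\qquad
B_i=(\partial_v+\partial_w+\zeta_i)B_{i-1},\qquad\zeta_i=(s_0+z_i-1)\cL .
\]
Each $A_i$ is supported in $0\le w\le u$. The distribution $A_0$ and all the $B_i$
are supported in $0\le w\le w_0$, where $w_0\cL=2r\log Y_1+\log Y_2$. Integration
by parts shows that the shift of $S[f]$ has become
\begin{equation}\label{rankone}
(A_l\otimes B_l)(f)=(A_0\otimes B_0)(f)-\sum_{i=1}^l(A_i\otimes B_{i-1})(Df).
\end{equation}

In case (a) this is supported in $w\le l(1-2\delta)+2w_0$. In case (b) each of the
last $l$ terms gives a matrix of rank one, since $Df=\phi\otimes\psi$. Each of them
is therefore used at most once in the expansion of the determinant. So a
determinant of size $n$ is supported in $w\le l(1-2\delta)+2nw_0$. For large $N$
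only markers $k\le q^{r(1-3\delta/2)}$ remain, which proves (i).
\end{proof}

By Lemmas \ref{orth} and \ref{adm} and polarisation, \eqref{dets} holds for the
family as well as for the model. So does \eqref{one}, for $f$ as in (a).

The same is true of \eqref{mixed} if $f$ is supported in $u<3/4$. Indeed, a Fourier
series writes $f$ as a rapidly convergent sum $\sum_i\phi_i(u)\psi_i(v)$ with fixed
supports, and
\[
|S^*[f]|^2=\sum_{i,k}S[\bar\phi_k\otimes\psi_i]\,\overline{S[\bar\phi_i\otimes\psi_k]} .
\]
Since $|S^*[\phi\otimes\psi]|=|S[\bar\phi\otimes\psi]|$, this expansion also gives,
for $f$ of fixed support in $u<3/4$ and a suitable $s=s(N)$,
\begin{equation}\label{sup}
\E\sup_{\|f\|_{C^s}\le1}|S^*[f]|^2\ll1 .
\end{equation}

\subsection{An estimate on the whole strip}
We now use the functional equation to remove the restriction on $u$. Let
$\Omega=[0,1]\times[0,\infty)$.

\begin{Lem}\label{strip}
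Uniformly for $f$ in bounded subsets of $C_c^\infty(\R^2)$,
\[
\big(\E\,1_\cE|S[f]-f(0,0)|^2\big)^{1/2}\le2\|Df\|_{L^2(\Omega)}+\epsilon,
\qquad\text{where }\epsilon\longrightarrow0 .
\]
\end{Lem}

\begin{proof}
By a partition of unity write $Df=\phi_1+\phi_2$, with supports in $u\le2/3$ and
$u\ge1/3$. Put
\[
f_1=\int_0^\infty\phi_1(u+r,v-r)\,dr,\qquad f_2=-\int_0^\infty\phi_2(u-r,v+r)\,dr .
\]
Then $Df_i=\phi_i$, and $f_2$ is supported in $u\ge1/3$. Lemma \ref{adm}(a) applies
to $f-f_2$, so $S[f-f_2]-f(0,0)$ has limiting norm $\|\phi_1\|_{L^2(\Omega)}$. It
remains to bound $S[f_2]$.

The conductor of $\pi\times\sigma$ is $q^m$ times a bounded integer. The functional
equation may thus be written
\begin{equation}\label{FE}
Z(x)=\varepsilon\,e^{-x}\,\Gamma_\sigma(x/\cL)\,\overline{Z(-\bar x)},
\qquad|\varepsilon|=1,\quad\Gamma_\sigma(0)=1 .
\end{equation}
On $\cE$ the archimedean parameters of $\pi\times\sigma$ are bounded and have real
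part at least $-\frac12+\frac1{2m^2+2}$. So $\Gamma_\sigma$ is holomorphic for
$\Re(z)\le0$, where it is bounded in vertical strips by a power of $2+|t|+|z|$. By
Stirling's formula, $\Gamma_\sigma(x/\cL)=1+O(|x|\cL^{-1/2})$ if $x$ is imaginary
or bounded.

Let $\hat f_2(x,v)=\int f_2(u,v)e^{xu}du$. Mellin inversion and \eqref{FE} give
$S[f_2]=\varepsilon S^*[f_\sigma]$, where
\[
f_\sigma(u,v)=\frac1{2\pi i}\int_{\Re(x)=-A\cL}\hat f_2(x,v)\,e^{-x(1-u)}\,\Gamma_\sigma(x/\cL)\,dx .
\]
Taking $A$ large, we see that the terms with $u\ge0.7$ are negligible. We may
therefore insert a fixed smooth cut-off to $u<3/4$. Moving the line to $\Re(x)=0$
shows that $f_\sigma(u,v)=f_2(1-u,v)+O(\cL^{-1/2})$ in every $C^s$. By \eqref{sup}
the error contributes $o(1)$ as $q\to\infty$. By \eqref{mixed} the main term has
limiting norm $\|\phi_2\|_{L^2(\Omega)}$.
\end{proof}

\subsection{Identification of the limit}
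It suffices to treat a sequence $(N,q,t)$ with $N\to\infty$, in which $q$ is as
large as we please in terms of $N$. Only countably many bounded sets of test
functions will be used, so we may suppose that all the limits above hold along it.

Let $\chi\in C_c^\infty(\R)$ equal $1$ on $[-1,2]$. For $x\in\CC$, $\Re(y)>0$ and
$V\ge1$ put
\[
f_{x,y}(u,v)=\chi(u)\chi(v/V)e^{-xu-yv}.
\]
Moving the contour to the left and using \eqref{FE}, we have on $\cE$
\[
S[f_{x,y}]=Z(x)M_y+o(1),\qquad
M_y=\sum_k\bM_k(\sigma)k^{-s_0-y/\cL}\chi\Big(\frac{\log k}{V\cL}\Big),
\]
locally uniformly in $x$. As $V\to\infty$ the function $Df_{x,y}$ tends to
$(x-y)e^{-xu-yv}$ in $L^2(\Omega)$. Lemma \ref{strip} has three consequences.

First, taking $x=y$, we find that $Z(y)M_y$ is close to $1$ in probability when $V$
is large.

Second, the entire functions $x\mapsto S[f_{x,1}]$ have locally bounded second
moments on $\cE$. So the random entire functions $Z(x)/Z(1)$ are tight. Let $\Phi$
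be any subsequential limit in law.

Third, in probability,
\begin{equation}\label{approx}
\frac{Z(x)}{Z(y)}\quad\text{is close to}\quad1+(x-y)\mathsf H[\phi,\psi],
\end{equation}
with any prescribed accuracy, provided that $\phi$ and $\psi$ are close enough to
$e^{-xu}$ in $L^2(0,1)$ and to $e^{-yv}$ in $L^2(0,\infty)$. In particular
$\Phi(y)\neq0$ almost surely for each $y$ with $\Re(y)>0$.

For $y$ in a countable dense subset of the half-plane $\Re(y)>0$ put
\[
J(y)=e^{-\Re(y)}\,\Phi(-\bar y)/\Phi(y).
\]
By \eqref{FE} we have $|J(y)|=1$. Let $y_1,\dots,y_k$ be distinct, let
$x_i=-\bar y_i$, and let $P$ be a polynomial in $k$ variables of degree at most one
in each. For each subset $I$ of the indices,
\begin{equation}\label{cauchy}
\prod_{i\in I}\frac{Z(x_i)}{Z(y_i)}
=\det\Big(\frac{Z(x_i)/Z(y_l)}{x_i-y_l}\Big)_{i,l\in I}\Big/\det\Big(\frac1{x_i-y_l}\Big)_{i,l\in I}.
\end{equation}
Insert \eqref{approx}, and expand in minors of the matrix
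$\mathsf H[\phi_i,\psi_l]$. By \eqref{dets} and Fatou's lemma,
\begin{equation}\label{fatou}
\E\,|P(J(y_1),\dots,J(y_k))|^2\le\mathcal G(P).
\end{equation}
Here $\mathcal G(P)$ is the value given by the right-hand side of \eqref{dets} when
$\phi_i=e^{-x_iu}$ on $(0,1)$ and $\psi_l=e^{-y_lv}$.

We compare this with a Haar distributed $U\in\mathrm U(n)$ and
$Z_n(x)=\det(1-e^{-x/n}U)$. In Frobenius notation \cite[I.3]{Mac},
\[
\frac{\det(1-aU)}{\det(1-bU)}=1+(b-a)\sum_{0\le i<n}\sum_{l\ge0}(-a)^ib^l\,s_{(l|i)}(U)
\qquad(|b|<1).
\]
By Giambelli's formula the minors of the matrix $(s_{(l|i)})$ are distinct Schur
functions, so they are orthonormal. It follows first that $Z_n(x)/Z_n(1)$ is tight.
Let $\Phi^*$ be a subsequential limit, and define $J^*(y)$ from it as above; again
$|J^*(y)|=1$. Next, expand as in \eqref{cauchy} and let $n\to\infty$ in the
resulting Riemann sums. This gives equality in \eqref{fatou} for $J^*$. Hence
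\[
\E\,|P(J(y_1),\dots,J(y_k))|^2\le\E\,|P(J^*(y_1),\dots,J^*(y_k))|^2 .
\]

Letting some of the $y_i$ coalesce, we obtain this inequality for every polynomial
$P$, by bounded convergence. The variables have modulus $1$, so it then holds for
every Laurent polynomial. The difference of the two sides is a positive
semi-definite form which vanishes at $P=1$. Thus $1$ is orthogonal to every $P$ for
this form, and $\E P(J)=\E P(J^*)$. The families $J$ and $J^*$ therefore have the
same law.

Finally, $J$ determines $\Phi$. If $\Phi_1$ and $\Phi_2$ give the same $J$, their
quotient $r$ satisfies $r(-\bar y)=r(y)$. It is then both meromorphic and
anti-meromorphic, so $r=r(1)=1$. Hence $\Phi$ and $\Phi^*$ have the same law, and
\begin{equation}\label{limit}
Z(x)/Z(1)\longrightarrow\Phi^*(x)\quad\text{in law, locally uniformly in }x .
\end{equation}
The rescaled eigenangles of $U$ converge to the sine process (see \cite{CNN}). By
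Hurwitz's theorem the zeroes of $\Phi^*(2\pi ix)$ form a sine process. A second
application of Hurwitz's theorem, to \eqref{limit}, proves Theorem \ref{main}. \qed

\section{Applications}

\begin{proof}[Proof of Theorem \ref{critical}]
On $\cE$ the zeroes of $Z$ in any bounded region are non-trivial for large $q$, and
they are symmetric under $x\mapsto-\bar x$. Almost surely the zeroes of $\Phi^*$
are simple and imaginary. If $Z/Z(1)$ is close to $\Phi^*$, a small disc about such
a zero contains exactly one zero of $Z$, which must be imaginary by symmetry.

The sine process has intensity $1$. By \eqref{limit} and Fatou's lemma, the
expected number, on $\cE$, of simple critical zeroes with $t<\gamma<t+2\pi/\cL$ is
at least $1-\epsilon^2/2$. This holds for all large $N$ and $q$, uniformly in
$|t|\le T=\log q$. Integrating over $t$ gives
\[
\E\,1_\cE\,\mathcal N_0(T)\ge\big(1-\epsilon^2/2+o(1)\big)\,T\cL/\pi .
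\]
On $\cE$ we have $\mathcal N(T)=T\cL/\pi+O(T\log T+\log q)$
\cite[Theorem 5.8]{IK}. The theorem follows from Markov's inequality and Lemma
\ref{arch}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{nonvan}]
Almost surely the sine process has no point at $0$. Thus $\Phi^*(0)\ne0$ almost
surely, and we apply \eqref{limit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{joint}]
Construct $a^\sharp$, $S$ and $\mathsf H$ for each $\pi_j$, using its own degree
$m_j$, and take $c$ in Section 3 to be divisible by all the conductors.

A product of determinants, one for each $j$, is admissible. Indeed, suppose that a
shift of rank $r$ contains $l_j$ copies of $\tilde\pi_j$. Then $\sum l_jm_j\le r$.
By \eqref{rankone} the markers in the $j$th determinant are at most
$q^{l_jm_j(1-2\delta)}$, apart from the short factors. This gives (i), and the
proof of (ii) is unchanged.

For $i\ne j$ the function $L(s,\pi_i\times\tilde\pi_j)$ is holomorphic and non-zero
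at $s=1$. So the cross terms $(b_1,b_1')$ in Lemma \ref{model} tend to $0$, and the
limiting inner product of two such products is the product of the expressions
\eqref{dets}. Thus \eqref{fatou} holds for polynomials in all the variables
$J_j(y)$, where $\mathcal G(P)$ is now the value attained by $k$ independent unitary
matrices. The remainder of Section 4.5 shows that the limit consists of $k$
independent copies of $\Phi^*$.

Finally suppose that $\pi_j=\pi\otimes\chi_j$. The zeroes in $\cZ_{\pi_j}$ at scale
$Y$ belong to $\cZ_\pi$ at scale $C'Y$, where $C'$ depends on $R$ and the $\chi_j$.
With $Y_0$ as in Lemma \ref{regular}, every $Y\in[Y_0^{1/2},Y_0/C']$ is therefore
regular for all the $\pi_j$.
\end{proof}

\end{document}
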